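\documentclass[aps,prl,twocolumn]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newcommand{\N}{\mathcal N}
\newcommand{\Pb}{\mathbb P}

\begin{document}

\title{Many-Body Localization in Disordered Spin Chains without Emergent Non-Abelian Symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spin-$\frac12$ chains in a random field, perturbed by arbitrary weak nearest-neighbor terms with random amplitudes. The random Heisenberg chain is an example. With no assumption on the spectrum, we prove that a quasi-local unitary makes the Hamiltonian diagonal apart from exponentially decaying couplings to a dilute set of inclusions. We then prove that many-body localization can fail only if the chain too often contains noncommuting local observables that are conserved to exponential accuracy. If the probability of such a pair on $n$ sites is at most $n^{-10}$, there is a complete set of quasi-local integrals of motion, the eigenstates obey an area law, and the light cone is logarithmic. This hypothesis follows from Imbrie's assumption of limited level attraction, but asks only for a power-law probability. We do not verify it, so unconditional localization remains open.
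\end{abstract}

\maketitle

A particle in a strong random potential does not diffuse \cite{Anderson}. Many-body localization (MBL) is the prediction that this survives interactions at positive energy density \cite{Gornyi,Basko,Oganesyan}, so that a disordered chain has a complete set of quasi-local integrals of motion and never thermalizes \cite{Serbyn,Huse}. The prediction is still disputed. Rare regions of weak disorder can act as internal baths and start avalanches \cite{DH}, and the numerical evidence drifts with system size \cite{Suntajs}. A recent introduction is \cite{Huveneers}.

The main rigorous result is due to Imbrie \cite{ImbriePRL,ImbrieJSP}. He derived MBL for an Ising chain in a weak transverse field from an assumption of limited level attraction (LLA): the smallest level spacing in a box of $n$ spins is below $\delta$ with probability at most $\delta^\nu C^n$. Without such an assumption, De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} diagonalized general weakly perturbed chains on an event whose probability decays exponentially with the length, and deduced that the conductivity vanishes; see also \cite{SS}. Localization is also known for the quantum sun model \cite{Sun} and in fixed energy intervals of the XXZ chain \cite{EK}.

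Here we describe typical long samples with no spectral hypothesis, and we isolate the one mechanism that could keep them from being localized. On a finite interval $\Lambda\subset\mathbb Z$, let
\begin{equation}\label{H}
H=\sum_{i\in\Lambda}h_iZ_i+\sum_i\big(J_iT_i+\gamma\Gamma_iV_i\big).
\end{equation}
The $Z_i$ are Pauli matrices. The operators $T_i,V_i$ are Hermitian, act on $\{i,i+1\}\cap\Lambda$ and have norm at most one, and $T_i$ is diagonal in the $Z$ basis. They are otherwise arbitrary. The couplings $h_i,J_i,\Gamma_i\in[-1,1]$ are independent, with densities bounded by $\rho$. Imbrie's model has $T_i=Z_iZ_{i+1}$ and $V_i=X_i$. The Heisenberg chain with random field and exchange has $T_i=0$ and $V_i=\frac13(X_iX_{i+1}+Y_iY_{i+1}+Z_iZ_{i+1})$.

Call an operator $S$ an \emph{$\epsilon$-symmetry} if
\begin{equation}\label{sym}
\|S\|\le1,\qquad \|[S,S^*]\|\ge\tfrac12,\qquad \|[H,S]\|\le\epsilon .
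\end{equation}
Its real and imaginary parts are then almost conserved and fail to commute. Our hypothesis is that there is ``no emergent symmetry'' of this kind:

\smallskip\noindent
\textbf{Assumption NES}$(\kappa,p,n_0)$. \emph{For all $n\ge n_0$ and all intervals $I\subset\Lambda$ of at most $n$ sites,}
\begin{equation}\label{NES}
\Pb\big(I\text{ supports an }e^{-\kappa n}\text{-symmetry}\big)\le n^{-p}.
\end{equation}

This follows from LLA. Indeed, $[H,S]=[H',S]$, where $H'$ is the Hamiltonian of $I$ extended by one site on each side. If the level spacings of $H'$ are at least $\delta$, the off-diagonal part $E$ of $S$ in its eigenbasis satisfies $\|E\|\le\|E\|_{\rm HS}\le2^{n/2+1}\epsilon/\delta$. Also $\|[S,S^*]\|\le4\|E\|$. So an $\epsilon$-symmetry forces a spacing below $20\cdot2^{n/2}\epsilon$. Under LLA, with $\kappa$ large, the left side of (\ref{NES}) is therefore exponentially small in $n$. We need only $n^{-10}$. The hypothesis is a natural one, since exact non-Abelian symmetries are believed to rule out MBL \cite{PV}.

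Below, $O_x$ is any operator of norm at most one on site $x$, $O_x(t)$ is its Heisenberg evolution, and $\theta>0$ is an absolute constant.

\begin{theorem}\label{t1}
Fix $\rho,\kappa,n_0$, an exponent $p\ge10$ and a rate $m>0$. There are $\gamma_0>0$ and $C$, independent of $\Lambda$, such that for $0<\gamma\le\gamma_0$, \textup{NES}$(\kappa,p,n_0)$ implies the following. Almost surely there are a unitary $U$ for which $U^*HU$ is diagonal, and lengths $\xi_x\ge1$ with
\begin{equation}\label{xi}
\Pb(\xi_x>d)\le\gamma^\theta d^{-p/2}\qquad(d\ge1),
\end{equation}
such that:

\textup{(i)} If $\xi_x=1$, then $\|U^*Z_xU-Z_x\|\le\gamma^\theta$.

\textup{(ii)} If $|x-y|\ge\max(\xi_x,\xi_y)$, then
\begin{align}
\|[U^*O_xU,O_y]\|&\le Ce^{-m|x-y|},\label{loc}\\
\max_\alpha|\langle O_x;O_y\rangle_\alpha|&\le Ce^{-m|x-y|},\label{cor}\\
\|[O_x(t),O_y]\|&\le C|t|e^{-m|x-y|}.\label{cone}
\end{align}
Here $\langle\,\cdot\,;\,\cdot\,\rangle_\alpha$ is the connected correlation in the eigenstate $\alpha=U|\sigma\rangle$, with $\sigma$ a spin configuration.

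\textup{(iii)} Each of these eigenstates has entanglement entropy at most $\gamma^\theta+2(\xi_x-1)$ across the bond $(x,x+1)$.
\end{theorem}

The operators $UZ_xU^*$ thus form a complete set of commuting quasi-local integrals of motion. With probability at least $1-\gamma^\theta$, a given spin has $|\langle Z_x\rangle_\alpha|\ge1-\gamma^\theta$ in all these eigenstates, and $\|Z_x(t)-Z_x\|\le2\gamma^\theta$ for all time. Part (iii) is the area law anticipated in \cite{ImbriePRL}. Without any assumption we have the following.

\begin{theorem}\label{t2}
Fix $\rho$ and $m>0$. For small $\gamma$, uniformly in $\Lambda$, there are almost surely a set $\mathcal C\subset\Lambda$ with $\Pb(x\in\mathcal C)\le\gamma^\theta$ and a unitary $U$ such that
\begin{equation}
U^*HU=\sum_{\text{intervals }I}H_I,\qquad\|H_I\|\le Ce^{-m|I|},
\end{equation}
where $H_I$ acts on $I$ and is diagonal unless $I$ meets $\mathcal C$. Moreover $\|U^*Z_xU-Z_x\|\le\gamma^\theta$ and \textup{(\ref{loc})} hold for all $x,y$.
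\end{theorem}

This is the picture from which avalanche theory starts \cite{DH}: localized spins with exponentially decaying couplings to sparse inclusions.

We state the limits of these results. We have not proved NES for any interacting model, so Theorem~\ref{t1} is conditional. The amplitudes $J_i,\Gamma_i$ must be random, as in \cite{ImbriePRL}. Under LLA, Imbrie obtains a decay rate of order $\log(1/\gamma)$ and tails smaller than any power. We obtain any prescribed rate and power once $\gamma$ is small enough.

The proof is a KAM iteration. From \cite{ImbriePRL,ImbrieJSP} we take buffer zones around resonant regions, the scaling of block energies, and the use of small fractional powers, which goes back to \cite{AM}. The probability recursion is that of multi-scale analysis \cite{FS,DK}. The new ingredient is to measure operators by the sum of the $s$th powers of their matrix elements, with $s$ tiny, and to reveal the disorder a few digits at a time. The sizes of the matrix elements are fixed by the earlier digits, and the new digits decide which are resonant. The resonant ones then carry a small fraction of the sum. Because $s$ is tiny, they are small enough to be left for the next step. This replaces the graph expansions of \cite{ImbrieJSP,DGHP}.

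\emph{Proof of Theorems \ref{t1} and \ref{t2}.} Both come from one construction; for Theorem~\ref{t2} we omit the repairs described below. Fix $s=10^{-3}$. Choose $\mu$ large, depending only on $\kappa$ and $m$, and then $\gamma$ small. Let $L_0=\frac1{200}\log(1/\gamma)$. Step $j\ge0$ uses
\begin{gather*}
L=(3/2)^jL_0,\qquad r=r_j=e^{-L},\qquad\delta=(j+1)^{-2},\\
w=\lceil4sL/\mu\rceil,\qquad W=\lceil L/\mu\rceil,\\
\ell=\lceil L/\delta\rceil,\qquad R=\lceil L^{1.01}\rceil .
\end{gather*}
For small $\gamma$ we have $1/\delta\le L^{0.001}$. We write $X\preceq Y$ for $X\le r^{-C/\mu}Y$, with $C$ depending only on $\kappa$. Such a factor absorbs constants, powers of $L$, and $2^{O(W)}$. By the choice of $\mu$ it is at most $r^{-s/10}$.

\emph{Cubes, cells and series.} Let $\lambda=(\lambda_a)$ list all the couplings. We say that $h_i$ belongs to $I$ if $i\in I$, and that $J_i,\Gamma_i$ do if $\{i,i+1\}\cap\Lambda\subset I$. Cut $[-1,1]$ at the points of $r_0\mathbb Z,\dots,r_j\mathbb Z$, and let $Q_j$ be the product of the intervals in which the $\lambda_a$ fall. Every decision made before step $j$ will be determined by $Q_j$, and all operators will be $C^2$ functions on $Q_j$. On the current cube we use the submultiplicative norm
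\[
[f]=\sup|f|+\sup\sum_a|\partial_af|+\tfrac12\sup\sum_{a,b}|\partial_a\partial_bf| .
\]

The chain is partitioned into intervals called \emph{cells}, initially single sites. Some cells are marked as \emph{cores}, initially none. Let $n(I)$ be the number of cells meeting $I$. A \emph{term} is an operator $f|\sigma\rangle\langle\tau|$ with a \emph{label} $I$. The label is a union of consecutive cells, $\sigma$ and $\tau$ are configurations on $I$, and $f$ depends only on couplings belonging to $I$. The \emph{size} of the term is $[f]^se^{\mu_jn(I)}$. The exponent starts at $\mu_0=\mu+4$ and drops by $\delta$ in each step and each repair, so $\mu_j\ge\mu$.

A \emph{series} $F$ is a list of terms, and $F_I$ is the sum of those with label $I$. Its norm $\N(F)$ is the maximum, over cells $c$, of the total size of the terms whose label contains $c$. The product of two terms with overlapping labels is zero or a single term, labelled by the union, and its size is at most the product of the sizes. Since $s<1$, the terms of $F$ that meet $k$ given cells and have more than $n$ cells satisfy
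\begin{equation}\label{tail}
\sum[f]\le\big(k\,\N(F)\,e^{-\mu n}\big)^{1/s}.
\end{equation}

\emph{Inductive hypothesis.} Let $L_*$ be the value of $L$ at the latest repair, or $L_0$ before the first. Put $g=e^{-C_0L_*/\mu}$, where $C_0$ will depend only on $\kappa$. At the start of step $j$ we have a unitary $U$ and series $D,P,G$ with $U^*HU=D+P+G$ on $Q_j$, and the following hold.

(a) The labels of $G$ meet a core, and those of $D$ and $P$ do not. The terms of $D$ are diagonal and have at most $\ell$ cells. All $D_I,P_I,G_I$ are Hermitian. Every coefficient has \emph{degree one}, meaning $\sum_a\lambda_a\partial_af=f$.

(b) $\N(P)\le r^{100s}$ and $\N(D+G)\le1/g$.

(c) If $c$ is a cell other than a core and $\sigma\ne\tau$ are configurations on $c$, then for some $\lambda_a$ belonging to $c$, throughout $Q_j$,
\begin{equation}\label{trans}
|\partial_aD_c(\sigma)-\partial_aD_c(\tau)|-2\sum_{I\supsetneq c}\|\partial_aD_I\|\ge g .
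\end{equation}

(d) Any $k$ consecutive cells contain at most $2k+20W'$ sites. Here $W'$ is the largest $W$ among the repairs that created one of these cells, or $0$ if there was none.

(e) If $\|O\|\le1$ and $O$ acts on $\{x\}$ or $\{x,x+1\}$, then $U^*OU=\sum_{I\ni x}O_I$, with $O_I$ acting on the label $I$ and
\begin{equation}\label{obs}
\sum_Ie^{\mu_jn(I)/s}\|O_I\|\le e^{2\mu_0/s}.
\end{equation}

For $j=0$ take $U=1$, $G=0$ and $P=\gamma\sum\Gamma_iV_i$, and use $\lambda_a=h_i$ in (c). The second bound in (b) and the bound in (c) then hold with a factor two to spare. The same will be true after each repair.

\emph{Resonances.} Let $P^{\rm long}$ consist of the terms of $P$ with more than $\ell$ cells, and $P^{\rm diag}$ of the other diagonal terms. For each remaining term, extend its label $I$ by $w$ cells on both sides, within $\Lambda$, to get $I^+$. Rewrite the term as a sum of terms labelled by $I^+$, one for each configuration on $I^+\setminus I$. The weight grows by at most $e^{2\mu_jw}\preceq r^{-8s}$, and by (d) the number of configurations is $\preceq1$. So the rewritten series has norm $\preceq r^{92s}$.

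Let $P^{\rm core}$ be the part whose labels now meet a core. To each other term $f|\sigma\rangle\langle\tau|$ we attach the energy difference
\begin{equation}
\Delta=\sum_{K\subset I^+}\big(D_K(\sigma)-D_K(\tau)\big).
\end{equation}
Only labels meeting $I$ contribute, so $[\Delta]\preceq1$.

Now reveal $Q_{j+1}$ and put $\eta=r^{5/4}$. Call the term \emph{resonant} if $|\Delta|<\eta$ somewhere on $Q_{j+1}$. The sides of $Q_{j+1}$ are at most $r^{3/2}$, so this implies $|\Delta(\lambda)|<2\eta$ at the actual couplings. The resonant and nonresonant terms form series $P^{\rm res}$ and $P^{\rm nr}$.

The configurations $\sigma,\tau$ differ on some cell, and (c) provides a coupling with $|\partial_a\Delta|\ge g$ on $Q_j$. Given $Q_j$, the couplings are independent, and $\lambda_a$ has density at most $\rho/\pi_a$, where $\pi_a$ is the probability of its interval. Hence the conditional probability of resonance is at most $4\rho\eta/(g\pi_a)$.

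If the label contains a given site $x$, then $\lambda_a$ is one of $O(\ell)$ couplings near $x$. For each of these, $\mathbb E\,\pi_a^{-1}$ is at most the number of intervals, which is $O(1/r)$. The sizes of the terms, computed on $Q_j$, do not depend on the new digits. Therefore the expected total size of the resonant terms whose labels contain $x$ is $\preceq r^{92s}\eta/r=r^{342s}$. We mark the cell of $x$ as a core if this total exceeds $r^{160s}$. By Markov's inequality,
\begin{equation}\label{markov}
\Pb(\text{the cell of $x$ is marked in step }j)\le r_j^{1/10}.
\end{equation}

\emph{Perturbation theory.} Let $fe$ be a nonresonant term, with $e=|\sigma\rangle\langle\tau|$. Then $[D,e]=(\Delta+\Delta')e$, where $\Delta'$ is a diagonal operator on the spins outside $I^+$. Each term of $D$ whose label $K$ meets $I$ and leaves $I^+$ contributes at most one summand $\pm f'|\zeta\rangle\langle\zeta|$ to $\Delta'$, and no other term contributes. These labels have $n(K)>w$. Thus
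\[
\Sigma_1=\sum[f']^se^{\mu_jn(K)}\preceq1,\qquad\Sigma_0=\sum[f']^s\preceq r^{4s}.
\]
On $Q_{j+1}$ we have $z=[1/\Delta]^s\preceq\eta^{-3s}=r^{-15s/4}$, so $z\Sigma_0\le\frac12$. Define
\begin{equation}
A=-\sum_{\text{nonresonant}}fe\sum_{k\ge0}(-\Delta')^k\Delta^{-k-1}.
\end{equation}
Then $A^*=-A$ and $[D,A]=-P^{\rm nr}$, and the coefficients of $A$ have degree zero.

Expand the $k$th power and label each product by $I^+\cup K_1\cup\dots\cup K_k$. At most two of the $K_i$ determine the endpoints of this interval, so only two need to carry their exponential weights. Relative to the size of $fe$, the orders $k=0$, $k=1$ and $k\ge2$ contribute at most $z$, $\Sigma_1z^2$ and $k^2\Sigma_1^2\Sigma_0^{k-2}z^{k+1}$. The sum is $\preceq r^{-45s/4}$. The labels have at most $3\ell$ cells, hence at most $7\ell$ sites, and
\begin{equation}
\N(A)\le r^{80s}.
\end{equation}

Let $A_k$ collect the terms of $A$ whose label starts in $[7k\ell,7(k+1)\ell)$. It acts on $[7k\ell,7(k+2)\ell)$. Its total size is at most $\beta=7\ell r^{80s}$, so $\|A_k\|\le r^{70}$. We replace $U$ by $Uu$, where $u$ consists of two layers of disjoint gates:
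\begin{equation}
u=\prod_{k\text{ even}}e^{A_k}\prod_{k\text{ odd}}e^{A_k}.
\end{equation}
For a series $F$, expand $u^*Fu$ in nested commutators, keeping only commutators of terms with overlapping labels. Let $F^{\ge q}$ be the part of order at least $q$ in $A$. The first-order part is $[F,A]$. We claim that, with the exponent lowered by $\delta$,
\begin{equation}\label{conj}
\N(F^{\ge q})\preceq r^{80qs}\N(F),\qquad q=1,2 .
\end{equation}

To see this, start from one term with label $I$, and give each occurrence of $A$ an extra weight $T=\delta/(16\beta)>1$. A gate whose interval meets $I$ multiplies the total size by at most $\sum_q(2T\beta)^q\le e^{\delta/4}$. The other gates of the layer do nothing. At most $2n(I)$ gates of a layer meet $I$, and labels only grow. So lowering the exponent by $\delta/2$ per layer restores the original size. The part of order at least $q$ therefore has at most $T^{-q}$ times that size. Labels grow by at most $28\ell$ sites on each side, which costs a factor $O(\ell)$ in $\N$. This proves (\ref{conj}). The same argument, with operator norms and $T=1$, preserves (e).

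\emph{Properties of the new Hamiltonian.} Since $[D,A]$ cancels $P^{\rm nr}$,
\begin{align*}
u^*(D+P+G)u={}&(D+P^{\rm diag})+(G+P^{\rm core}+G^{\ge1})\\
&+(P^{\rm long}+P^{\rm res}+P^{\ge1}+D^{\ge2}).
\end{align*}
The three brackets are the new $D$, $G$ and $P$, except that we move into $G$ every term that meets a core, old or new. Property (a) is preserved.

Lowering the exponent multiplies the size of a long term by at most $e^{-\delta\ell}\le r$. The resonant terms that avoid the cores have norm at most $r^{160s}$, by the marking rule. Together with (\ref{conj}), this shows that the new $P$ has norm $\preceq r^{160s}$. Hence
\begin{equation}\label{newP}
\N(P)\le r_{j+1}^{105s}.
\end{equation}
The norm $\N(D+G)$ grows by at most $r^{50s}$. Adding $P^{\rm diag}$ lowers the left side of (\ref{trans}) by at most $2r^{100}$, and removing terms that meet a core cannot lower it. Summed over the steps since the last repair, these changes are covered by the spare factor two. The step is complete.

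\emph{Repairs.} Whenever a step ends with the new $L$ at least $L_*^{5/4}$, we try to absorb the cores before going on. All parameters now have their new values, and $Q$ is the new cube. We have (\ref{newP}), and the old $g$ satisfies $g\ge r^{1/\mu}$. So the constants in this part do not depend on $C_0$. We call a quantity \emph{negligible} if it is $\preceq r^{100}$.

An \emph{isolated cluster} is a nonempty set of cores that fits in $W$ consecutive cells and is at least $R$ cells from every other core. Extend its convex hull by $W$ cells on each side, within $\Lambda$, to get $B_0$. Extend four more times to get $B_1\subset B_2\subset B_3\subset B_4$. By (d), $B_3$ has at most $40W$ sites and $B_4$ at most $42W$. The cluster is \emph{repairable} if $B_4$ supports no $\frac12e^{-100\kappa W}$-symmetry at any point of $Q$.

For a repairable cluster, let $M$ be the sum of the terms of $G$ with labels in $B_0$ and the terms of $D$ with labels in $B_3$. It acts on $B_3$ and commutes with $Z_y$ for $y\notin B_0$. Fix a point of $Q$. Let $\psi,\psi'$ be orthonormal eigenvectors of $M$ that have definite spins outside $B_0$ and the same spins outside $B_1$. We claim that their energy difference $\Delta$ satisfies
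\begin{equation}\label{gap}
|\Delta|\ge g_1:=\tfrac14e^{-100\kappa W}.
\end{equation}

Put $S_0=|\psi\rangle\langle\psi'|$, so that $[M,S_0]=\Delta S_0$. Consider the other terms that meet $B_3$. Those of $P$ have negligible sum by (\ref{tail}) and (\ref{newP}). A term of $D$ that avoids $B_1$ commutes with $S_0$. All remaining terms of $D$ and $G$ have more than $W$ cells, so their sum is negligible by (\ref{tail}). Thus $S=US_0U^*$ satisfies $[H,S]=\Delta S$ up to a negligible error, and $\|S\|=\|[S,S^*]\|=1$.

By (e), a site or bond operator $O$ at a distance of $d$ cells from $B_3$ has $\|[S,O]\|=\|[S_0,U^*OU]\|\preceq e^{-\mu d/s}$. Let $S'$ be the average of $S$ under conjugation by all Pauli products outside $B_4$. Then $\|S-S'\|\le\sum_{y\notin B_4}\max\|[S,O_y]\|$, which is negligible by (d). So are the commutators of $S$ with the two bonds leaving $B_4$. The averaging commutes with taking commutators with the part of $H$ inside $B_4$, and it annihilates commutators with the part outside. Hence $\|[H,S']\|\le|\Delta|+r$. So $S'$ is a $(|\Delta|+r)$-symmetry supported in $B_4$, and (\ref{gap}) follows from repairability.

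In particular, for each configuration outside $B_0$, the corresponding block of $M$ has level spacings at least $g_1$. The entries of $M$ have norm $[\,\cdot\,]\preceq1$, so $M$ varies by $\preceq r$ over $Q$. The Riesz formula, on circles of radius $g_1/2$, shows that the eigenvalues and the entries of the spectral projections have norm $\preceq1$. By first-order perturbation theory they have degrees one and zero.

Apply the projections to the eigenvectors at the center of $Q$ and normalize. This gives a unitary $\Omega$ on $B_3$ that diagonalizes $M$ and commutes with $Z_y$ for $y\notin B_0$. Its entries have degree zero and norm $\preceq1$. We merge $B_3$ into a single cell $c$, which is not a core, and replace $U$ by $U\Omega$. We do this for all repairable clusters at once.

Enlarge each label to a union of new cells. This does not increase $n(I)$, and conjugation by $\Omega$ preserves operator norms, so (e) holds. Rewriting a term on its enlarged label and conjugating it multiplies its size by a factor $\preceq1$ for each new cell it meets. New cells are at least $R/2$ cells apart, and $L/R\ll\delta$. So all but one of these factors are paid for by lowering the exponent by $\delta$.

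The new $D$ consists of $D_c=\Omega^*M\Omega$ for each new cell, and of the old terms of $D$ that are in no $M$ and meet no repaired $B_0$. The latter commute with every $\Omega$. All other terms go into $G$ if they meet a surviving core, and into $P$ otherwise. A term that passes from $D$ or $G$ into $P$ had more than $W$ cells in some $B_3$. Merging these cells gains a factor $e^{-\mu W}\le r$. Therefore $\N(P)\preceq r^{105s}$, which is at most $r^{100s}$, and $\N(D+G)\preceq1$.

\emph{Transversality after a repair.} For an old cell, the left side of (\ref{trans}) has not decreased. For the new cell $c$ and configurations $\sigma\ne\tau$, we compute $\partial_aD_c(\sigma)$ as the expectation of $\partial_aM$ in $\Omega|\sigma\rangle$. There are two cases.

Suppose first that $\sigma$ and $\tau$ differ on an old cell $c_0\subset B_3\setminus B_1$. Take the coupling $\lambda_a$ that (c) provides for $c_0$. Every term depending on $\lambda_a$ has a label containing $c_0$. Those that also meet $B_0$ have more than $W$ cells and are negligible. The other terms of $M$ depending on $\lambda_a$ are functions of spins outside $B_0$, so they contribute $\partial_aD_I(\sigma)$ to $\partial_aD_c(\sigma)$. The terms outside $M$ are already counted in the sum in (\ref{trans}) for $c_0$. So the left side of (\ref{trans}) for $c$ is at least that for $c_0$, minus $r$.

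Suppose instead that $\sigma$ and $\tau$ agree outside $B_1$. Then $\Delta=D_c(\sigma)-D_c(\tau)$ obeys (\ref{gap}). A term of $M$ that depends on a coupling not belonging to $B_2$ either has more than $W$ cells or avoids $B_1$. In the second case it contributes equally for $\sigma$ and $\tau$. So the derivatives of $\Delta$ in these couplings have negligible sum.

Since $\Delta=\sum_a\lambda_a\partial_a\Delta$ and $|\lambda_a|\le1$, some coupling belonging to $B_2$ has $|\partial_a\Delta|\ge g_1/(200W)$ at the center of $Q$. As $[\Delta]\preceq1$, half this bound holds throughout $Q$. A term of the new $D$ with label $I\supsetneq c$ that depends on this coupling comes from an old label that met $B_2$ and left $B_3$. Such terms are negligible.

In both cases the left side of (\ref{trans}) is at least $r^{C/\mu}$, with $C$ depending only on $\kappa$. We can therefore choose $C_0$ so that (b) and (c) hold for the new $L_*$, with a factor two to spare.

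It remains to check (d). Undoing a repair turns $k$ consecutive cells into at most $k(1+18W/R)+9W$ cells. The product of the factors $1+18W/R$ over all repairs is close to one. The sum of the $W$'s is dominated by its largest term. This gives (d).

\emph{Multi-scale iteration.} Each operation above inspects only $O(R)$ further sites, and $R$ grows geometrically with $j$. By induction, the cells and cores meeting a set $X$, and the terms with labels in $X$, are determined by the couplings within distance $L^{1.1}$ of $X$.

Let $L_{(k)}$ and $W_{(k)}$ be the values at the $k$th repair, with $L_{(0)}=L_0$. They are deterministic, and $L_{(k-1)}^{5/4}\le L_{(k)}\le\frac32L_{(k-1)}^{5/4}$. Let $p_k$ be the maximum over $x$ of the probability that $x$ lies in a core just after repair $k$, with $p_0=0$. By (\ref{markov}), the probability that the cell of $x$ is marked between repairs $k-1$ and $k$ is at most $q_k=2e^{-L_{(k-1)}/10}$.

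Write $L=L_{(k)}$ and $W=W_{(k)}$, and suppose that $x$ lies in a core after repair $k$. If its cell is in an isolated cluster, that cluster was not repairable. Since the sides of $Q$ are at most $r$, the interval of radius $42W$ about $x$ then supports an $e^{-100\kappa W}$-symmetry at the actual couplings. By NES this has probability at most $(100W)^{-p}$. This is the only use of the assumption.

Otherwise there are two core sites within $L^{1.1}$ of $x$ and at least $W$ apart. Either one of them was marked after repair $k-1$, or both were in cores just after it. The last two events are independent, because $W\gg L_{(k-1)}^{1.1}$. Hence
\begin{equation}
p_k\le(100W)^{-p}+3L^{1.1}q_k+9L^{2.2}p_{k-1}^2 .
\end{equation}
For $p\ge10$ and small $\gamma$, induction gives $p_k\le L_{(k)}^{2-p}$.

Let $p_k'$ be the corresponding probability just before repair $k$. Then $p_k'\le p_{k-1}+q_k\le CL_{(k)}^{-4(p-2)/5}$. Also $p_k'\le2r_0^{1/10}$, by summing (\ref{markov}) over all steps. A geometric mean of the two bounds, with weights $\frac{15}{16}$ and $\frac1{16}$, gives
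\begin{equation}\label{pk}
W_{(k)}\,p_k'\le Cr_0^{1/160}L_{(k)}^{-p/2}.
\end{equation}

\emph{The limit.} Since $\Lambda$ is finite, (\ref{pk}) and the Borel--Cantelli lemma show that almost surely there are no cores after finitely many steps. The product of the rotations converges and $P\to0$. So the limiting $U$ diagonalizes $H$, and it satisfies (e) with exponent $\mu$.

Let $\xi_x$ be the largest value of $120W_{(k)}$ over the repairs that create a cell within distance $40W_{(k)}$ of $x$, and let $\xi_x=1$ if there are none. Such a repair requires a core within $80W_{(k)}$ of $x$. So (\ref{xi}) follows by summing (\ref{pk}). If $|x-z|\ge\xi_x/3$, every repair that creates a cell meeting $[x,z]$ has $40W_{(k)}\le|x-z|$. By (d),
\begin{equation}\label{dist}
n([x,z])\ge|x-z|/4 .
\end{equation}

If $\xi_x=1$, no $\Omega$ acts on $x$. In each step only two gates act on $x$, and each is within $r^{70}$ of the identity. Summing over the steps gives (i).

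Take $\mu\ge8sm$. Then (\ref{loc}) follows from (\ref{obs}) and (\ref{dist}). For (\ref{cor}), keep only the labels with at most $n([x,y])/2$ cells in $U^*O_xU$ and $U^*O_yU$. The truncated operators have disjoint supports, so they are uncorrelated in the product state $|\sigma\rangle$. The error is at most $Ce^{-m|x-y|}$.

For (\ref{cone}), let $x<y$. Split $H=H_-+H_+$ into the terms to the left and right of the midpoint, and let $D_\pm$ be the diagonal part of $U^*H_\pm U$. These commute, and their sum is $U^*HU$. Taking diagonal parts preserves (\ref{obs}). So by (\ref{dist}), both $[D_+,U^*O_xU]$ and $[D_-,U^*O_yU]$ have norm at most $Ce^{-m|x-y|}$. The left side of (\ref{cone}) equals
\[
\big\|\big[e^{itD_+}U^*O_xUe^{-itD_+},\;e^{-itD_-}U^*O_yUe^{itD_-}\big]\big\| .
\]
This vanishes at $t=0$, and its rate of growth is at most $Ce^{-m|x-y|}$.

For (iii) we use the incremental entangling theorem \cite{SIE}: if an anti-Hermitian $A$ acts on $k$ spins, then $e^A$ changes the entanglement entropy of any pure state, across any cut, by at most $Ck\|A\|$. One gate per layer can straddle the bond, so the gates contribute at most $\sum_jC\ell r_j^{70}\le\gamma^\theta$. A rotation $\Omega$ that straddles it contributes at most $40W_{(k)}\log2$. These contributions sum to at most $2(\xi_x-1)$. This proves Theorem~\ref{t1}.

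For Theorem~\ref{t2}, make no repairs. The cells remain single sites, and NES is never used. Let $\mathcal C$ be the union of all cores. Then (\ref{markov}) gives $\Pb(x\in\mathcal C)\le\gamma^\theta$. The norm $\N(D+G)$ stays below its initial value plus one, while $P\to0$. Let $H_I$ be the limit of $(D+G)_I$ along a subsequence. The bound on $H_I$ follows from (\ref{tail}), and the bounds on $U$ follow as above. $\square$

In summary, a strongly disordered chain of the form (\ref{H}) is always quasi-locally equivalent to localized spins coupled to sparse inclusions. The inclusions can be absorbed, and MBL follows, unless noncommuting conserved observables appear on $n$ sites with probability greater than $n^{-10}$. To prove MBL unconditionally for these chains, it remains to exclude that possibility.

\end{document}
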